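\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}{Question}
\newcommand{\tr}{\operatorname{Tr}}
\newcommand{\E}{\mathbb E}
\newcommand{\dg}{^{\mathrm d}}
\newcommand{\av}{^{\mathrm{av}}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

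\title{\bf Edge statistics for random band matrices\\ in dimensions five and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the largest eigenvalues of complex Gaussian random band matrices on $(\mathbb Z/L\mathbb Z)^d$, $d\ge5$, with bandwidth $W$. For $W\ge L^{\alpha_d+\epsilon}$, where $\alpha_d=(8-d)_+/(8+d)$, we prove that they form an Airy point process translated by an independent Gaussian variable, and that their eigenvectors are delocalized. When $d\ge8$ this covers every $W\ge L^\epsilon$. The largest eigenvalue obeys the Tracy--Widom law if and only if $W\gg L^{1/3}$. It is Gaussian below this threshold, and the two laws are convolved at the threshold. The earlier theorem of Liu and Zou, for unimodular entries, requires $W\ge L^{1/3+\epsilon}$. We show that the exponent $1/3$ cannot be lowered in their model, so the Tracy--Widom law does not persist down to the predicted bandwidth $L^{(1-d/6)_+}$.
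\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Random band matrices}

Let $\Lambda_L=[-L/2,L/2)^d\cap\mathbb Z^d$ be the discrete torus with $N=L^d$ sites. A random band matrix (RBM) is a Hermitian matrix $H$ indexed by $\Lambda_L$, with centred entries that are independent up to symmetry. Its variances $S_{xy}=\E|H_{xy}|^2$ are concentrated where $|x-y|$ is of order at most $W$, so a row has about $M=W^d$ significant entries. For $W=L$ this is a Wigner matrix, and the largest eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ have Airy statistics on the scale $N^{-2/3}$ \cite{TW,Sos}. We ask what happens to these statistics as $W$ decreases.

In the bulk of the spectrum, delocalization is known for $W\ge L^{1/2+\epsilon}$ when $d=1$ \cite{YY,ER}, and for $W\ge L^\epsilon$ when $d\ge2$ \cite{DYYY2,DYYY3}. At the edge, Sodin \cite{Sod} found the threshold $W=L^{5/6}$ in dimension one. Liu and Zou \cite{LZ} proved Airy statistics, with a deterministic shift of the edge, for unimodular entries and
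\begin{equation}\label{LZrange}
W\gg L^{1-d/6}\quad(d<4),\qquad W\ge L^{1/3+\epsilon}\quad(d\ge4).
\end{equation}
Their later papers \cite{LZ1,LZ2} treat sub-Gaussian entries and general variance profiles. The mixing condition of \cite{LZ1} reaches the optimal bandwidth for $d\le2$, but rules out a shift of the edge. Yang and Yin \cite{YYedge} proved delocalization of edge eigenvectors for $d=1,2$, and list the high-dimensional case as open. We know of no result on edge statistics below \eqref{LZrange} when $d\ge5$.

In \cite{LZ} the critical bandwidth is predicted to be $L^{(1-d/6)_+}$, and Section 6 of that paper raises the following problems.

\medskip\noindent{\bf Problem 1.} Do the mean-field edge statistics hold in high dimension for all $W\ge L^\epsilon$? More generally, what happens between $L^{(1-d/6)_+}$ and $L^{1/3}$?

\smallskip\noindent{\bf Problem 2.} Decide whether the edge eigenvectors are delocalized.

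\medskip
We work with the following model. The eigenvalues of a translation-invariant matrix $S$ are denoted by $\hat S(k)$, $k\in\frac{2\pi}L\Lambda_L$.

\begin{definition}[\textbf{Gaussian and unimodular RBM}]\label{model}
Let $1\le W\le L$. A \emph{profile} is a symmetric, stochastic, translation-invariant matrix $S$ such that, for a fixed constant $C_*$,
\begin{itemize}
\item[(A1)] $C_*^{-1}\le MS_{00}\le C_*$, and $S_{xy}\le C_*(S^2)_{xy}$ for all $x,y$;
\item[(A2)] $0\le\hat S(k)\le1-C_*^{-1}\min(1,W^2|k|^2)$ for all $k$.
\end{itemize}
The \emph{Gaussian RBM} is the centred Gaussian Hermitian matrix with $\E H_{xy}H_{y'x'}=S_{xy}\delta_{xx'}\delta_{yy'}$. In the \emph{unimodular RBM} of \cite{LZ}, the variables $H_{xy}/\sqrt{S_{xy}}$ are uniform signs on the diagonal. Off the diagonal they are uniform signs (real case) or uniform phases (complex case).
\end{definition}

The profile of \cite{LZ}, namely $S_{xy}\propto\sum_{n\in\mathbb Z^d}f((x-y+nL)/W)$ with $f$ a Gaussian density, satisfies (A1) and (A2).

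\subsection{Main results}

Let $\fa_1>\fa_2>\cdots$ be the Airy point process of the GUE, and let $\mathcal Z$ be an independent standard Gaussian variable. Put
\begin{equation}\label{sigma}
\alpha_d=\frac{(8-d)_+}{8+d},\qquad
\sigma^2=\frac1{N^2}\sum_{k\ne0}\frac{\hat S(k)}{(1-\hat S(k))^2},\qquad
\varsigma=\sigma+N^{-2/3}.
\end{equation}
Thus $\alpha_5=3/13$, $\alpha_6=1/7$, $\alpha_7=1/15$, and $\alpha_d=0$ for $d\ge8$. For $d\ge5$ we have $N^{-1}(S_{00}-N^{-1})\le\sigma^2\le C/(NM)$, so $\varsigma^2$ is comparable to $(NM)^{-1}+N^{-4/3}$. For the profile of \cite{LZ} and $1\ll W\ll L$, one finds $\sigma^2\sim\zeta(\frac d2-1)f(0)/(NM)$.

\begin{theorem}[\textbf{Airy statistics with a Gaussian shift}]\label{main}
Let $H$ be a Gaussian RBM with $d\ge5$ and $W\ge L^{\alpha_d+\epsilon}$ for a fixed $\epsilon>0$. There are deterministic numbers $a_N$ such that, for every fixed $n$, the L\'evy--Prokhorov distance between the laws of
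\[
\Big(\frac{\lambda_1-a_N}{\varsigma},\ \big(N^{2/3}(\lambda_1-\lambda_i)\big)_{2\le i\le n}\Big)
\quad\text{and}\quad
\Big(\frac{\sigma\mathcal Z+N^{-2/3}\fa_1}{\varsigma},\ (\fa_1-\fa_i)_{2\le i\le n}\Big)
\]
tends to zero as $L\to\infty$.
\end{theorem}

\begin{corollary}[\textbf{Three regimes}]\label{three}
Under the assumptions of Theorem \ref{main}, the following limits hold in distribution.
\begin{itemize}
\item[(i)] If $W\gg L^{1/3}$, then $(N^{2/3}(\lambda_i-a_N))_{i\le n}\to(\fa_i)_{i\le n}$.
\item[(ii)] If $W\asymp L^{1/3}$ and $N^{2/3}\sigma\to\sigma_0$, then $(N^{2/3}(\lambda_i-a_N))_{i\le n}\to(\fa_i+\sigma_0\mathcal Z)_{i\le n}$.
\item[(iii)] If $W\ll L^{1/3}$, then $(\lambda_1-a_N)/\sigma\to\mathcal Z$, while the rescaled gaps converge to those of the Airy process, independently of $\mathcal Z$.
\end{itemize}
\end{corollary}

\begin{theorem}[\textbf{Delocalization at the edge}]\label{deloc}
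Under the assumptions of Theorem \ref{main}, fix a small $\nu>0$. Outside an event of probability smaller than every power of $N^{-1}$, each unit eigenvector $\psi_i$ with $\lambda_i\ge\lambda_1-N^{-2/3+\nu}$ satisfies $\|\psi_i\|_\infty^2\le N^{-1+2\nu}$.
\end{theorem}

\begin{theorem}[\textbf{Optimality of the exponent $1/3$}]\label{unimod}
Let $H$ be a real or complex unimodular RBM, in any dimension, with $M\gg\log N$. There is $c>0$ such that, for large $L$,
\[
\sup_{a\in\mathbb R}\mathbb P\big(|\lambda_1-a|\le c\,(NM)^{-1/2}\big)\le1-c .
\]
In particular, if $W\ll L^{1/3}$, then $N^{2/3}(\lambda_1-a_N)$ is not tight for any deterministic sequence $a_N$.
\end{theorem}

\begin{remark}
For the Gaussian RBM, $N^{-1}\tr H$ has variance $S_{00}/N$ and is independent of $H-N^{-1}\tr H$. So the last conclusion of Theorem \ref{unimod} holds there for every $W\ll L^{1/3}$. With Corollary \ref{three}, this shows that for $d\ge5$ the Tracy--Widom law holds with some deterministic centring if and only if $W\gg L^{1/3}$. The answer to the first question in Problem 1 is therefore negative for $\lambda_1$, and positive for the gaps when $d\ge8$.
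\end{remark}

\begin{remark}
Theorems \ref{main} and \ref{deloc} are proved for complex Gaussian entries only. For unimodular entries we prove only Theorem \ref{unimod}. We do not prove that $\alpha_d$ is optimal when $5\le d\le7$. Heuristically, a region of side $rW$ has its own Gaussian shift, of size $M^{-1}r^{-d/2}$, and confining an edge state to the region costs energy $r^{-4}$. These balance at $r=L/W$ exactly when $W=L^{(8-d)/(8+d)}$. This suggests that the critical dimension is eight, a value which also appears in the non-rigorous theory of Harris and Lubensky \cite{HL}.
\end{remark}

\begin{remark}
A transition from Tracy--Widom to Gaussian fluctuations is known for sparse Erd\H os--R\'enyi graphs, by work of Huang, Landon and Yau \cite{HLY}, He and Knowles \cite{HK}, and Huang and Yau \cite{HY}. Theorem \ref{main} is its analogue for band matrices. Those variance profiles have a spectral gap of order one, whereas ours may have gap $(W/L)^2\ll M^{-1}$.
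\end{remark}

\subsection{Key ideas for proofs}

We use no diagram expansion. Instead we follow the resolvent $G=(E-H)^{-1}$ at real energies $E>\lambda_1$, where it is positive definite.

\begin{itemize}
\item[(i)] \textbf{A controlled flow.} We build $H$ as a Brownian motion and let $E$ follow a random characteristic, as in \cite{vSW,YY,YYedge}. Two feedback terms keep $E$ at the right distance from the edge, so we never need to know where the edge is.
\item[(ii)] \textbf{A random potential in the drift.} The drift of $G$ contains a diagonal matrix $A$ which is too large to be treated as a perturbation in operator norm. We show that $G^{1/2}AG^{1/2}$ is nevertheless small, by following $GAG$ and $GAGAG$ along the flow.
\item[(iii)] \textbf{Concentration of the long waves.} Only long-wavelength errors grow along the flow. They have mean zero by translation invariance, and we bound them afresh at each scale by a concentration inequality. This combination is familiar from stochastic homogenization \cite{GO}. A matrix supermartingale gives the variance bound that produces $\alpha_d$, and later the Gaussian shift.
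\item[(iv)] \textbf{Adding a GUE component.} Our estimates show that a small GUE component changes the edge statistics only by a deterministic translation. With this component present, the Br\'ezin--Hikami formula \cite{BH} gives the Airy process, as in Johansson's work \cite{Joh}.
\end{itemize}

\subsection{Structure of the paper}

Section \ref{sec:flow} defines the flow and computes its drifts and martingales. Section \ref{sec:ind} proves the main estimate by induction on scales. Section \ref{sec:edge} derives Theorems \ref{main} and \ref{deloc}. Section \ref{sec:uni}, which is independent of the others, proves Theorem \ref{unimod}. Section \ref{sec:open} lists open questions.

\medskip\noindent{\bf Notation.} Constants $C,c>0$ do not depend on $L$ or $W$. An event holds \emph{with high probability} (w.h.p.) if its complement has probability smaller than every power of $N^{-1}$, uniformly over profiles with the same $C_*$. For a matrix $P$, let $P\dg$ be its diagonal, and put
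\[
P^\circ=(|P_{xy}|^2),\qquad \cS[P]=SP\dg,\qquad \la P\ra=N^{-1}\tr P .
\]
The kernels $S,T,\Pi$ act on vectors. In products with resolvents, a vector stands for a diagonal matrix; this applies in particular to the rows $S_x$ and $\Pi_x$. The matrix with all entries $1/N$ is $J$, and $S^\perp=S-J$. The operator and Hilbert--Schmidt norms are $\|P\|$ and $\|P\|_2$, and $|P|_q$ is the largest $\ell^q$ norm of a row or column. We also use
\[
\|P\|_S^2=\sum_{x,y}S_{xy}|P_{xy}|^2,\qquad \|P\|_\loc=\max_x\|S_x^{1/2}PS_x^{1/2}\| .
\]
Inequalities between Hermitian matrices are in the sense of quadratic forms. By (A1),
\begin{equation}\label{Snorm}
\|P\|_S^2\le C\sum_a\|S_a^{1/2}PS_a^{1/2}\|_2^2,\qquad\text{so that}\quad
\|P\|_S^2\le C\,\tr Q\,\|Q\|_\loc\ \text{ if }\pm P\le Q .
\end{equation}

\section{A controlled resolvent flow}\label{sec:flow}

In Sections \ref{sec:flow}--\ref{sec:edge} we work under the assumptions of Theorem \ref{main}.

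\subsection{The flow and the main estimate}

Let $H_s$, $0\le s<1$, be the Hermitian Brownian motion with $H_s\overset{d}{=}\sqrt s\,H$, so that $dH\,P\,dH=\cS[P]\,ds$. Throughout,
\[
t=1-s,\qquad \chi=1/t .
\]
We call $\chi$ the \emph{level}; note that $\int\chi\,ds=\log\chi$. The drift of an It\^o process $P$ is written $\dot P$. The \emph{rate} of a continuous Hermitian matrix martingale $\cM$ is $\|(d\cM)^2/ds\|$. The scalar martingale $\int\tr(P\,dH)$ has rate $\|P\|_S^2$. The matrix Freedman inequality \cite{Tro,BGM} states that
\[
\mathbb P\Big(\exists s:\ \|\cM_s\|\ge x,\ \int_0^s\text{rate}\le v\Big)\le2Ne^{-x^2/2v}.
\]
For polynomially bounded rates, a union bound over dyadic $v$ gives, w.h.p.\ for all $s$,
\begin{equation}\label{freedman}
\|\cM_s\|\le\log N\,\Big(\int_0^s\text{rate}\Big)^{1/2}+N^{-100}.
\end{equation}

Define
\begin{gather*}
G=(E-H_s)^{-1},\quad A=\cS[G]-m,\quad B=G^{1/2}AG^{1/2},\quad T=G^\circ,\\
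X=tG^2,\quad Y=GAG,\quad Z=t^3G^3,
\end{gather*}
where the scalars $E=E_s$ and $m=m_s$ solve
\begin{equation}\label{control}
E_0=m_0=1,\qquad \dot E=m+e,\qquad \dot m=2\la Y\ra-e\la G^2\ra,\qquad e=\tfrac t2(\la X\ra-1).
\end{equation}
At $s=0$ we have $G=X=Z=T=1$ and $A=0$. It\^o's formula gives
\begin{equation}\label{dG}
\begin{gathered}
dG=G\,dH\,G+G(A-e)G\,ds,\qquad dA=\cS[G\,dH\,G]+\dot A\,ds,\\
\dot A=\cS[Y]-2\la Y\ra-e\big(\cS[G^2]-\la G^2\ra\big).
\end{gathered}
\end{equation}
The matrix $T$ is positive semidefinite, since $\la f,Tf\ra=\|G^{1/2}fG^{1/2}\|_2^2$. Let $T\av$ be its average over all translations of the torus, and put $D=T-T\av$.

With $\ell=L/W$, the two quantities that govern our errors are
\[
\varepsilon(\chi)=\frac{\min(\chi,\ell^2)^{(8-d)_+/4}}{M}+\frac{\chi^3}N,\qquad
\fb(\chi)=\frac1M+\frac{\chi^2}N .
\]
They satisfy $M^{-1}\le\varepsilon\le\chi\fb$. The assumption on $W$ enters through the bounds
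\begin{equation}\label{Wuse}
M\ge N^\epsilon,\qquad\varepsilon(\chi)\le N^{-\epsilon/2}+\chi^3/N,\qquad \ell^2\le N^{1/3-\epsilon/9}.
\end{equation}

Fix a small $\theta>0$ and a large $C_0=C_0(d)$, and put $\Theta=N^\theta$ and $\Gamma=\Theta^{1/C_0}$. We write $a\lesssim b$ if $a\le\Gamma^Cb$ for large $N$, with an exponent $C$ that depends on $d$ only. A pair $(\chi_1,\xi)$ is \emph{admissible} if
\begin{equation}\label{adm}
\Theta\,\varepsilon(\chi_1)\le\xi^6\le\Theta^{-1}.
\end{equation}
As $C_0$ is large, each factor $\Gamma^C$ below is smaller than $\xi^{-0.001}$. Given $\xi$, put
\[
\Omega=\xi^{-4.4}\,t\,GAGAG\ \ge0 .
\]
The process \eqref{control} itself does not depend on $\theta$ or $\xi$. The next proposition is our main estimate. Its proof is completed in Section \ref{sec:ind}.

\begin{proposition}\label{flow}
Let $(\chi_1,\xi)$ be admissible and $s_1=1-1/\chi_1$. Then w.h.p., for all $s\le s_1$, we have $G>0$ and
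\begin{equation}\label{bounds}
\begin{aligned}
&|G-1|_3\le\xi,&&\|G\|\le\Gamma\chi^2,&&\|B\|\le\xi^{2.1}\chi,&&\|D\|\le\xi^{0.9}\chi,\\
&|X-1|_\infty\le\xi^{2.1},&&|Y|_\infty\le\xi^{2.9},&&|\Omega|_\infty\le1,&&\|Z\dg-1\|_\infty\le\xi^{0.9}.
\end{aligned}
\end{equation}
\end{proposition}

\subsection{Drifts and martingales}

Fix an admissible pair, and let $\tau$ be the first time at which one of the bounds \eqref{bounds} is an equality. Until the end of Section \ref{sec:close}, all statements concern times $s\le\tau\wedge s_1$. Put $u=X\dg-1$ and $y=Y\dg$.

The row sums of $T$ are the entries of $(G^2)\dg$, and $|S|_{3/2}\le CM^{-1/3}\le\xi^2$. Hence \eqref{bounds} gives
\begin{gather}
\|T\|\le|T|_1\le(1+\xi^{2.1})\chi,\qquad |TS|_{3/2}\le C\xi^2,\qquad |TS|_\infty\le C\chi/M,\label{Tb}\\
|e|\le\xi^{2.1}t,\quad\pm\dot G\lesssim\xi^{2.1}\chi G,\quad \|\dot A\|\lesssim\xi^{2.9},\quad Y^2\lesssim\xi^{4.4}\chi^3\Omega,\quad \Omega\le\xi^{-0.2}\chi G.\label{basic}
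\end{gather}
For $P\ge0$ we have $|P|_2^2\le\|P\|\,|P|_\infty$. This and H\"older's inequality give
\begin{equation}\label{rows}
\begin{gathered}
|X|_2^2+|Z|_2^2\lesssim\chi^3,\qquad|\Omega|_2^2\lesssim\xi^{-0.2}\chi^3,\qquad|Y|_2^2\lesssim\xi^{4.4}\chi^3,\\
|Y|_3\lesssim\xi^{2.43}\chi,\qquad|TS|_2^2\le\xi^6\chi .
\end{gathered}
\end{equation}
For $\alpha>0$, separating the small and the large entries of $TS$ gives a decomposition
\begin{equation}\label{split}
TS=T'+T'',\qquad|T'|_\infty\le\xi^6t^2/\alpha^2,\qquad|T''|_1\le C\alpha\chi .
\end{equation}
We often use that $|(GfG)_{ab}|^2\le(T|f|)_a(T|f|)_b$ for every vector $f$. In particular,
\begin{equation}\label{GfG}
\|GfG\|_S\le\|T|f|\|_2 .
\end{equation}

The martingale part of $A$ produces the It\^o terms $\cC[P]\,ds=dH\,P\,dA$ and $\mathcal Q\,ds=dA\,G\,dA$.

\begin{lemma}\label{cross}
We have $\|\cC[G]\|\lesssim\xi^3$ and $\|\cC[Y]\|+\|\mathcal Q\|\lesssim\xi^{4.43}\chi$.
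\end{lemma}

\begin{proof}
Explicitly, $\cC[P]_{ax}=\sum_{b,z}S_{ab}S_{xz}P_{bx}G_{zb}G_{az}$. By Cauchy--Schwarz,
\[
|\cC[P]_{ax}|^2\le(SP^\circ)_{ax}(TS)_{ax}(STS)_{ax}.
\]
H\"older's inequality and the Schur test give $\|\cC[P]\|\le C\xi^2|SP^\circ|_{3/2}^{1/2}$. The last factor is at most $C\xi$ for $P=G$, and at most $|Y|_3$ for $P=Y$.

Next, $\mathcal Q$ is the entrywise product $G\circ\Sigma$, where $\Sigma_{xz}\,ds=dA_x\,dA_z$. The coefficient of $dH_{ab}$ in $dA_x$ is $(GS_xG)_{ba}$, whose modulus is at most $((TS)_{ax}(TS)_{bx})^{1/2}$. Take $\alpha=\xi^{3/2}$ in \eqref{split}. Let $dA'_x$ contain the terms for which both $(TS)_{ax}$ and $(TS)_{bx}$ belong to $T'$, and let $dA''_x$ contain the others. With the corresponding covariances, $\mathcal Q\le2G\circ\Sigma'+2G\circ\Sigma''$. For the first part,
\[
\|G\circ\Sigma'\|\le\|G\|\max_x\Sigma'_{xx}\le\|G\|\,|T'|_\infty^{1/2}|TS|_{3/2}^{3/2}\lesssim\xi^{4.5}\chi .
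\]
In the second part the coefficients are bounded by $T''_{ax}+T''_{bx}$. Thus $\Sigma''$ is bounded entrywise by $2T''^*(1+S)T''$, and $|\Sigma''|_{3/2}\le C\alpha\xi^2\chi$. Therefore
\[
\|G\circ\Sigma''\|\le4|TS|_2^2+|G-1|_3|\Sigma''|_{3/2}\le C\xi^{4.5}\chi.\qedhere
\]
\end{proof}

Write $\cO(\eta)$ for a Hermitian matrix $R$ with $\pm R\lesssim\eta\chi(X+\Omega)$. The entries of such a matrix are $\lesssim\eta\chi$.

\begin{lemma}\label{drift}
The drifts are
\begin{align}
\dot X&=G(Su-\la u\ra)G+\chi\la u\ra(X-Z)+t(YG+GY),\label{dX}\\
\dot Y&=2G(Sy-\la y\ra)G+\cO(\xi^3),\label{dY}\\
\dot\Omega&=G\cS[\Omega]G-\chi\Omega+\cO(\xi^{0.03}),\label{dO}\\
\dot Z&=G\cS[Z]G-\chi Z+\cO(\xi^{2.1}),\label{dZ}\\
\dot T&=TST+R,\qquad\pm R\lesssim\xi^{2.1}\chi T.\label{dT}
\end{align}
Moreover $t(YG+GY)=\cO(\xi^{2.2})$ and $\dot X=\cO(\xi^{2.1})$.
\end{lemma}

\begin{proof}
For $\|P\|\le1$, Cauchy--Schwarz and \eqref{basic} give
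\begin{equation}\label{forms}
G(P+P^*)G=\cO(1),\qquad GPY+YP^*G=\cO(\xi^{2.2}\chi).
\end{equation}
It\^o's formula gives $\dot X=G(Su)G+t(YG+GY)-2teG^3$, which is \eqref{dX} because $e=t\la u\ra/2$. The last sentence of the lemma follows from \eqref{forms} and $Z\lesssim X$. With $\Xi=GAGAG=\xi^{4.4}\chi\Omega$, we also have
\begin{align*}
\dot Y={}&G\big(\cS[Y]+\dot A+\cC[G]+\cC[G]^*\big)G+2\Xi-e(GY+YG),\\
\dot\Xi={}&G\cS[\Xi]G+G\big(\mathcal Q+\cC[Y]+\cC[Y]^*\big)G+\big\{G\big(\cS[Y]+\dot A+\cC[G]+\cC[G]^*\big)Y+\text{h.c.}\big\}\\
&+3G^{1/2}B^3G^{1/2}-e(G\Xi+\Xi G+Y^2),\\
\dot Z={}&G\cS[Z]G-\chi Z+\big\{t^2G(Su)G^2+t^3G^2Y+\text{h.c.}\big\}+t^3GYG-3et^3G^4 .
\end{align*}
Now apply \eqref{dG}, \eqref{basic}, \eqref{forms} and Lemma \ref{cross}. For the terms not of the form \eqref{forms}, use $\pm G^{1/2}B^3G^{1/2}\le\|B\|\Xi$, $\pm GYG\le\|B\|G^3$, and
\[
\pm(G\Xi+\Xi G)\le t^2\|G\|\|B\|^2G^2+\chi^2\Xi\lesssim\xi^{4.2}\chi^3(X+\Omega).
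\]
This proves \eqref{dY}--\eqref{dZ}. In \eqref{dT}, $\la f,Rf\ra=2\tr(fGf\dot G)$ for real $f$, and \eqref{basic} applies.
\end{proof}

\begin{lemma}\label{noise}
W.h.p., the entries of the martingale parts of $X,Y,\Omega,Z$ are $\lesssim\xi^{2.4},\xi^3,\xi^{0.7},\xi$ respectively. The martingale part of $tT$ has operator norm $\lesssim\xi$.
\end{lemma}

\begin{proof}
Three kinds of terms occur, with the following bounds on the rate of the entry $(x,z)$:
\begin{align*}
G\,dH\,P:&\quad\textstyle\sum_b(TS)_{xb}|P_{bz}|^2\le C\xi^2|P|_2^{2/3}|P|_\infty^{4/3},\\
P\,dH\,P:&\quad|P|_2^2\,|SP^\circ|_\infty,\\
G\,dA\,P:&\quad\|TSf\|_2^2\le C\xi^6\big(\chi|P|_\infty^2+|P|_2^2\big),\qquad f_b=|G_{xb}P_{bz}| .
\end{align*}
The third line starts from \eqref{GfG}. There we write $G=1+(G-1)$, and use \eqref{rows} for the first part. For the second part we use Young's inequality $\|TSh\|_2\le|TS|_{3/2}\|h\|_{6/5}$ with $\|h\|_{6/5}\le|G-1|_3|P|_2$.

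Up to adjoints, the martingale parts and their rates are as follows.
\begin{itemize}
\item For $X$, the term is $G\,dH\,X$. Treating $P=1$ by \eqref{Tb} and $P=X-1$ by the first line, the rate is $\lesssim\xi^{4.8}\chi$.
\item For $Y$, the terms $G\,dH\,Y$ and $G\,dA\,G$ have rates $\lesssim\xi^6\chi$.
\item For $\Omega$, the terms $G\,dH\,\Omega$, $\xi^{-4.4}tY\,dH\,Y$ and $\xi^{-4.4}tG\,dA\,Y$ have rates $\lesssim\xi^{1.4}\chi$.
\item For $Z$, the terms $G\,dH\,Z$ and $tX\,dH\,X$ have rates $\lesssim\xi^2\chi$.
\end{itemize}
The first claim now follows from \eqref{freedman}.

For $T$, let $f$ be a unit vector and let $\mathcal K$ have nonnegative entries with $|\mathcal K|_{3/2}\le\zeta$. Then
\begin{equation}\label{kernel}
\sum_{a,b}\mathcal K_{ab}|(GfG)_{ab}|^2\lesssim\zeta\chi^3 .
\end{equation}
Indeed, the entries of $\mathcal K$ below $\zeta t^2$ contribute at most $\zeta t^2\|GfG\|_2^2\le\zeta t^2\|G\|^2\|T\|$. The other entries have row and column sums at most $\zeta\chi$, so they contribute at most $\zeta\chi\|T|f|\|_2^2$. The rate of $tT$ is at most $4t^2$ times the supremum of the left side of \eqref{kernel} for $\mathcal K=TS$. Hence it is $\lesssim\xi^2\chi$.
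\end{proof}

\subsection{Diffusive smoothing}

A \emph{cube average} $\Pi$ is either $J$ or the average over a centred cube of odd side $r<L$. Its volume $V$ is $N$ or $r^d$ respectively. For $\chi\ge\Gamma$, let $\Pi(\chi)=J$ if $W\sqrt\chi/\Gamma\ge L$. Otherwise take for $r$ the largest odd integer not exceeding $W\sqrt\chi/\Gamma$. For this choice,
\begin{equation}\label{vol}
V\gtrsim\min(M\chi^{d/2},N),\qquad\chi^3/V\lesssim\varepsilon(\chi).
\end{equation}

\begin{lemma}\label{smooth}
W.h.p., whenever $\chi\ge\Gamma$, we have $\|T(1-\Pi(\chi))\|\le C\chi/\Gamma$.
\end{lemma}

\begin{proof}
Let $\hat T(k)\ge0$ be the eigenvalues of $T\av$. We have $|1-\hat\Pi(k)|\le C\min(1,\chi W^2|k|^2/\Gamma^2)$ and $\|D\|\le\chi/\Gamma$. So it suffices to show that $\hat T(k)\le C\chi/\Gamma$ when $W^2|k|^2\ge\Gamma t$.

Averaging \eqref{dT} over translations shows that $\hat T$ has drift $\hat S\hat T^2+O(\xi\chi^2)$. Put $t_n=\Gamma^{-n}$. For $t\in[t_{n+2},t_n]$, Lemma \ref{noise} and Gronwall's inequality show that $\hat T$ differs by $\lesssim\xi\chi$ from the solution of $\dot z=\hat Sz^2$ with the same value at $t=t_n$. We prove by induction that there are constants $c_n>0$ with
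\begin{equation}\label{IR}
\hat T(k)\le\frac1{t+c_n\min(t_n,W^2|k|^2)}+\xi^{1/2}\chi\qquad\text{for }t\in[t_{n+2},t_{n+1}].
\end{equation}
For $n=0$ the solution is $(1-s\hat S)^{-1}$, and (A2) applies.

Suppose \eqref{IR} holds for $n$, and take $t=t_{n+1}$. Since $\hat T(0)=\la G^2\ra=(1+O(\xi))\chi$, we get $\hat T(0)-\hat T(k)\ge c\chi$ when $W^2|k|^2\ge t$. For smaller $k\ne0$, choose an integer $j$ with $t\le W^2|jk|^2\le4t$. The entries of $T\av$ are nonnegative and $1-\cos jx\le j^2(1-\cos x)$, so
\[
\hat T(0)-\hat T(k)\ge j^{-2}\big(\hat T(0)-\hat T(jk)\big).
\]
Thus $\hat T(0)-\hat T(k)\ge c\chi\min(1,W^2|k|^2/t)$ for all $k$. Solving $\dot z=\hat Sz^2$ from these values gives \eqref{IR} for $n+1$. The number of steps is bounded, and \eqref{IR} implies the required bound.
\end{proof}

\section{Induction on scales}\label{sec:ind}

We say that $\mathbf C(\chi_0)$ holds if the following is true w.h.p. For all $s$ with $\Gamma/2\le\chi\le\chi_0$, all $E>\lambda_1(H_s)$ at which $\chi/2\le\la G^2\ra\le2\chi$, and all cube averages $\Pi$,
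\begin{equation}\label{conc}
\chi\|\Pi G\dg-\la G\ra\|_\infty+\|\Pi X\dg-\la X\ra\|_\infty+t\|\Pi D\Pi\|\lesssim\Theta\chi^2\sqrt{\fb(\chi)/V}.
\end{equation}
Suppose that $\Pi=\Pi(\chi')$ with $\chi\le\chi'\le2\chi$. If $\Pi=J$, the left side of \eqref{conc} vanishes. Otherwise $\chi\lesssim\ell^2$ and $\fb\lesssim M^{-1}$, so the right side is $\lesssim\Theta\chi^{2-d/4}/M\lesssim\Theta\varepsilon(\chi)$. In both cases the left side is $\lesssim\xi^6$. This computation is the source of the exponent $\alpha_d$.

\subsection{Closing the estimates}\label{sec:close}

\begin{proposition}\label{close}
If $\mathbf C(\chi_0)$ holds, then Proposition \ref{flow} holds for all admissible pairs with $\chi_1\le\Gamma\chi_0$.
\end{proposition}

\begin{proof}
We show that w.h.p.\ each bound in \eqref{bounds} holds at time $\tau\wedge s_1$ with its right side halved. Then $\tau>s_1$ by continuity.

Call $\Gamma\le\chi\le\chi_0$ the \emph{middle range}. The remaining times have $\int\chi\,ds\le2\log\Gamma$, so a growth rate $C\chi$ costs only a factor $\Gamma^C$ there. Write $\Pi=\Pi(\chi)$. By Lemma \ref{smooth}, \eqref{Tb} and the Riesz--Thorin theorem,
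\begin{equation}\label{RT}
\|T(1-\Pi)\|_{\ell^q\to\ell^q}\le C\chi\,\Gamma^{-2\min(1/q,\,1-1/q)}\qquad(\chi\ge\Gamma).
\end{equation}

\smallskip\noindent\textbf{Step 1: $G-1$.} By \eqref{basic} and \eqref{rows}, $|\dot G|_3\le|Y|_3+|e|\chi|X|_3\lesssim\xi^2\chi$. The rate of $G_{xz}$ is $(TST)_{xz}$. So the martingale part satisfies $|\cM|_3^2\le2\log^2N\int|TST|_{3/2}\,ds+N^{-10}$. For $\chi\le\Gamma$ we have $|TST|_{3/2}\lesssim M^{-1/3}$. For $\chi\ge\Gamma$, writing $TST=T(1-\Pi)ST+T\Pi ST$ gives
\[
|TST|_{3/2}\le C\chi\Gamma^{-2/3}\xi^2+C\chi^2V^{-1/3}.
\]
By \eqref{vol} and \eqref{adm}, $|\cM|_3=o(\xi)$.

\smallskip\noindent\textbf{Step 2: $X$ and $Y$.} Consider a vector process with $v_0=0$ and $\dot v=jTS(v-\la v\ra)+h$, where $j\in\{1,2\}$. Suppose that $\|h\|_\infty\lesssim\eta\chi$, that the martingale part is $\lesssim\eta$, and that $\|\Pi v-\la v\ra\|_\infty\lesssim\eta$ in the middle range. Define $q$ by $N^{1/q}=\Gamma$. Since
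\[
TS(v-\la v\ra)=T(1-\Pi)Sv+TS(\Pi v-\la v\ra),
\]
its $\ell^q$ norm in the middle range is at most $C\chi\Gamma^{-2/q}\|v\|_q+\Gamma^C\eta\chi$. As $\Gamma^{-2/q}\log N\to0$, Gronwall's inequality gives $\|v\|_\infty\le\|v\|_q\lesssim\eta$.

By \eqref{dX}, Lemma \ref{noise} and \eqref{conc}, this applies to $v=u$ with $\eta=\xi^{2.2}$. Here the diagonal of $\chi\la u\ra(X-Z)$ is $O(\xi^3\chi)$. Inserting $\|u\|_\infty\lesssim\xi^{2.2}$ in \eqref{dX} and integrating gives $|X-1|_\infty\lesssim\xi^{2.2}$.

For $v=y$ we need a bound on $\Pi y-\la y\ra$. Fix $s$ in the middle range, put $s'=s-\xi^{0.05}t$, and keep $\Pi=\Pi(\chi)$ fixed on $[s',s]$. The vector $\Pi G\dg-\la G\ra$ has drift
\[
\Pi y-\la y\ra-e\chi(\Pi u-\la u\ra).
\]
It is $\lesssim\xi^6t$ at both endpoints, by \eqref{conc}. Its entries have rates at most $C\chi^2/V$, by \eqref{GfG}, so its martingale part is $\lesssim(\chi/V)^{1/2}\lesssim\xi^3t$. Hence the time average of $\Pi y-\la y\ra$ over $[s',s]$ is $\lesssim\xi^{2.95}$. By \eqref{dY} and Lemma \ref{noise}, $y$ varies by $\lesssim\xi^{2.95}$ on this interval. So $\|\Pi y-\la y\ra\|_\infty\lesssim\xi^{2.95}$ at time $s$. We conclude that $\|y\|_\infty\lesssim\xi^{2.95}$, and then $|Y|_\infty\lesssim\xi^{2.95}$ by \eqref{dY}.

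\smallskip\noindent\textbf{Step 3: $\Omega$ and $Z$.} Both $w=\Omega\dg$ and $w=Z\dg-1$ start at zero and satisfy $\dot w=(TS-\chi)w+h$. By \eqref{dO} and \eqref{dZ}, $\|h\|_\infty\lesssim\xi^{0.03}\chi$ and $\|h\|_\infty\lesssim\xi^{2.1}\chi$ respectively. By \eqref{Tb}, the propagator of $TS-\chi$ has norm at most $2$ on $\ell^\infty$. With Lemma \ref{noise} we get $|\Omega|_\infty\lesssim\xi^{0.03}$ and $\|Z\dg-1\|_\infty\lesssim\xi$.

\smallskip\noindent\textbf{Step 4: $D$.} Let $\tilde D$ be $tD$ minus its martingale part, and let $P=tT\av S\ge0$. By \eqref{dT} and Lemma \ref{noise}, the derivative of $\tilde D$ is $\chi(P\tilde D+\tilde DP-\tilde D)$, up to an error of norm $\lesssim\xi\chi$. Hence, for almost every $s$ and an extremal unit eigenvector $\phi$ of $\tilde D$,
\[
\frac d{ds}\|\tilde D\|\le\chi\big(2\la\phi,P\phi\ra-1\big)\|\tilde D\|+\Gamma^C\xi\chi .
\]
In the middle range, let $\Pi^\sharp$ project onto the modes with $\hat\Pi(k)\ge1/2$. By Lemma \ref{smooth}, $P\le\Pi^\sharp+C/\Gamma$. By \eqref{conc} and Lemma \ref{noise}, $\|\Pi^\sharp\tilde D\Pi^\sharp\|\lesssim\xi$.

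Suppose that $\tilde D\phi=\|\tilde D\|\phi$; the other sign is symmetric. Put $\phi_1=\Pi^\sharp\phi$, $\phi_2=\phi-\phi_1$ and $q_i=\la\phi_i,\tilde D\phi_i\ra$. Then $2(q_1+q_2)=\|\tilde D\|+\la\phi_1-\phi_2,\tilde D(\phi_1-\phi_2)\ra\ge0$. Therefore
\[
\big(2\|\phi_1\|^2-1\big)\|\tilde D\|=q_1-q_2\le2q_1\lesssim\xi .
\]
So the growth rate of $\|\tilde D\|$ in the middle range is at most $C\chi/\Gamma$, and $t\|D\|\lesssim\xi$.

\smallskip\noindent\textbf{Step 5: $\|G\|$.} For a fixed integer $p\geq4$, the drift of $\tr G^p$ is
\[
p\tr(G^{p-1}\dot G)+\frac p2\sum_{i=2}^p\big\la(G^i)\dg,S(G^{p+2-i})\dg\big\ra .
\]
The first term and the terms $i=2,p$ together are at most $(p+o(1))\chi\tr G^p$. The sequence $i\mapsto(G^i)_{xx}$ is log-convex and $(G^3)_{xx}\le2\chi^3$, so the other terms are at most $C_p\chi^3\tr G^{p-1}$. By Young's inequality, the drift of $t^{2p}\tr G^p$ is at most $C_pN\chi$. Its expectation at $\tau\wedge s_1$ is thus at most $C_pN\log N$. Since $p$ is arbitrary, Markov's inequality gives $\|G\|\le\Gamma\chi^2/2$ w.h.p.

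\smallskip\noindent\textbf{Step 6: $\|B\|$.} Let $p\ge6$ be even, and put $P=G^{1/2}dH\,G^{1/2}$ and $Q=G^{1/2}dA\,G^{1/2}$. The first-order terms in the drift of $\tr B^p=\tr(GA)^p$ are
\[
p\tr\big((B-eG)B^p\big)+p\tr\big(G^{1/2}\dot AG^{1/2}B^{p-1}\big).
\]
The first of these is $o(\chi)\tr B^p$. The second-order terms are constant multiples of
\begin{gather*}
\tr(PB^iPB^j)\quad(i+j=p,\ i,j\ge1),\qquad\tr(PB^iQB^j)\quad(i+j=p-1),\\
\tr(QB^iQB^j)\quad(i+j=p-2).
\end{gather*}
The terms of the first two kinds with $\min(i,j)\le1$ are traces of $G^{1/2}B^{\max(i,j)}G^{1/2}$ against $\cS[Y]$, $\cC[G]$, $\cC[Y]$ or their adjoints.

For the remaining terms, work in an eigenbasis of $B$, with eigenvalues $b_\mu$. In the mixed terms use $2|P_{\mu\nu}Q_{\nu\mu}|\le|b_\mu||P_{\mu\nu}|^2+|b_\mu|^{-1}|Q_{\nu\mu}|^2$. Young's inequality for the powers of $|b_\mu|$ and $|b_\nu|$ then bounds all remaining terms by multiples of $\tr(PB^2PB^{p-2})$ and $\tr(Q^2B^{p-2})$. These are the traces of $G^{1/2}B^{p-2}G^{1/2}$ against $\cS[GAGAG]$ and $\mathcal Q$.

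By \eqref{bounds}, \eqref{basic} and Lemma \ref{cross}, the drift of $\tr B^p$ is therefore at most
\[
o(\chi)\tr B^p+C_p\Gamma^C\chi\sum_{j=1,2}(\xi^{2.2}\chi)^j\tr|B|^{p-j},
\]
with $C$ independent of $p$. So the drift of $t^p\tr B^p$ is at most $C_pN\chi(\Gamma^C\xi^{2.2})^p$. As in Step 5, $\|B\|\lesssim\xi^{2.2}\chi$ w.h.p.
\end{proof}

\subsection{Concentration}

In this subsection $(\chi_1,\xi)$ is admissible, and we assume that Proposition \ref{flow} holds for all admissible pairs of level at most $\chi_1$. Put
\[
U=X+\xi\Omega .
\]

\begin{lemma}\label{local}
W.h.p., for all $s\le s_1$, we have $\|X\|_\loc\lesssim\xi^{4.2}$ and $\|U\|_\loc\lesssim\Theta^2\chi\fb(\chi)$.
\end{lemma}

\begin{proof}
For Hermitian $P$ and $Q$, the martingale $S_x^{1/2}(P\,dH\,Q+Q\,dH\,P)S_x^{1/2}$ has rate at most
\[
2\|P\cS[QS_xQ]P\|_\loc+2\|Q\cS[PS_xP]Q\|_\loc .
\]
We have $\cS[GS_xG]=\sum_z(TS)_{zx}S_z$, and $\|PS_zP\|_\loc\le\|P\|_\loc^2$ when $P\ge0$. So \eqref{split} with $\alpha=1/\Gamma$ gives, for $P\ge0$,
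\begin{equation}\label{locrate}
\|P\cS[GS_xG]P\|_\loc\le\Gamma^2\xi^6t^2\|P\|\|P\|_\loc+C\chi\|P\|_\loc^2/\Gamma .
\end{equation}

Let $\mu$ be the running maximum of $\|X\|_\loc$, which starts at $O(1/M)$. Since $\cS[XS_xX]\le C\xi^{4.2}$, the rate of $S_x^{1/2}XS_x^{1/2}$ is at most $\chi(\Gamma^C\xi^{4.2}\mu+C\mu^2/\Gamma)$. In the drift \eqref{dX} we use $\pm t(YG+GY)\le\chi X/\Gamma+\Gamma t^2Y^2$ and \eqref{basic}. This gives $\|\dot X\|_\loc\le\chi(2\mu/\Gamma+\Gamma^C\xi^{4.4})$. By \eqref{freedman}, $\mu\le o(\mu)+\Gamma^C\xi^{4.2}$, which is the first claim.

We always have $\|U\|_\loc\le|U|_\infty\le3$. So for the second claim we may assume that $\Theta^2\chi\fb(\chi)$ is small. On each earlier dyadic range of levels we may then use Proposition \ref{flow} with $\xi^6$ comparable to $\Theta\chi\fb(\chi)$. Let $\mu$ now be the running maximum of $\|G\|_\loc$. By \eqref{basic} the drift contributes $o(\mu)$. By \eqref{locrate} the rate is at most $\chi(\Gamma^C\Theta\fb\mu+C\mu^2/\Gamma)$. Hence $\mu\lesssim\Theta\fb$. Finally, $U\lesssim\chi G$ by \eqref{bounds} and \eqref{basic}.
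\end{proof}

Let $\E_s$ denote conditional expectation given the Brownian motion up to time $s$. For a smooth real function $F$ of a Hermitian matrix, define $\nabla F$ by $dF=\tr(\nabla F\,dH)$. The Clark--Ocone formula reads
\begin{equation}\label{CO}
F(H_{s_1})-\E F(H_{s_1})=\int_0^{s_1}\tr\big(\E_s[\nabla F(H_{s_1})]\,dH_s\big).
\end{equation}
All our gradients are deterministically bounded by $N^C$. By Doob's inequality, the complement of a high-probability event then contributes negligibly to $\E_s\nabla F$, w.h.p.\ for all $s$. We omit these contributions.

\begin{lemma}\label{super}
\begin{itemize}
\item[(a)] For $s\le\tau\wedge s_1$, we have $\pm(\E_sX_{\tau\wedge s_1}-X_s)\le\xi U_s$.
\item[(b)] Suppose that w.h.p.\ $\nabla F(H_{s_1})$ is a bounded sum of terms $P^*Q$ or $Q^*P$, with $\|P\|_2\le\mathsf p$ and $Q^*Q\le\mathsf q^2X_{s_1}$. Then w.h.p.\ $|F-\E F|\lesssim\Theta\,\mathsf{pq}\sqrt{\fb(\chi_1)}$.
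\item[(c)] Let $F$ take values in real symmetric matrices. Suppose that w.h.p., for all real unit vectors $f$, the gradients of the entries $(Ff)_z$ have the form in \textup{(b)}, with $\sum_z\|P_z\|_2^2\le\mathsf p^2$. Then the same bound holds for $\|F-\E F\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Lemma \ref{drift} gives $\pm\dot X\le\xi^{1.05}\chi U$. Since $\cS[\Omega]\le1$, it also gives $\dot\Omega\le2\chi X$. Hence $\dot U\le3\xi\chi U$, and the stopped process $t^{3\xi}U$ is a matrix supermartingale. Integrating the bound on $\dot X$ proves (a).

For random matrices $P$ and $Q$, duality and Cauchy--Schwarz give $\|\E P^*Q\|_2^2\le\E\|P\|_2^2\,\|\E Q^*Q\|$. Apply this to $PS_a^{1/2}$ and $QS_a^{1/2}$, restricted to the good event, and sum over $a$. By \eqref{Snorm}, part (a) and Lemma \ref{local},
\[
\|\E_sP^*Q\|_S^2\le C\mathsf p^2\mathsf q^2\|U_s\|_\loc\lesssim\Theta^2\mathsf p^2\mathsf q^2\chi\fb(\chi).
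\]
Now \eqref{CO} and \eqref{freedman} give (b). In (c), the rate is $\sup_f\sum_z\|\E_s\nabla(Ff)_z\|_S^2$, and it obeys the same bound.
\end{proof}

\begin{proposition}\label{reset}
The property $\mathbf C(\chi_1/4)$ holds.
\end{proposition}

\begin{proof}
Fix a level $\chi\in[\Gamma/2,\chi_1/4]$, and let $s_2$ be the time of level $4\chi$. By Brownian scaling it suffices to prove \eqref{conc} for the matrix $H_{s_2}$, with $E$ defined by $\la G^2\ra=\chi'$ for a fixed $\chi'\in[\chi/3,2\chi]$. Indeed, $\|G\|\le\sqrt{N\chi'}$ deterministically, so a union bound over a fine grid then covers all $s$, $\chi'$ and $\Pi$.

This $E$ is a smooth, translation-invariant function of the matrix, with gradient $\rho=G^3/\tr G^3$. W.h.p.\ $E\ge E_{s_2}$. Hence $G^2\le4\chi X_{s_2}$, $\|G\|\lesssim\chi^2$ and $|T|_1\le C\chi$. Proposition \ref{flow} at level $\chi/4$, after scaling, provides a point to the right of $E$ at which $\la G^3\ra\ge c\chi^3$. So the same bound holds at $E$. Thus $\rho=P^*Q$ with $Q=G$, $P=G^2/\tr G^3$ and $\mathsf{pq}\lesssim N^{-1/2}\le V^{-1/2}$.

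We apply Lemma \ref{super}, at level $4\chi$, to the three functions
\[
\chi\tr(\Pi_zG),\qquad t\tr(\Pi_zG^2),\qquad t\,\Pi T\Pi .
\]
Their derivatives in $E$ are $\lesssim\chi^2$; for the last one, use $0\le-\partial_ET\le2\|G\|T$. At fixed $E$, their gradients are built from $Q=\Pi_z^{1/2}G$, for which $\mathsf q^2\le4\chi/V$, and from
\[
P=\chi\Pi_z^{1/2}G,\qquad P=t\Pi_z^{1/2}G^2,\qquad P_z=t\Pi_z^{1/2}G(\Pi f)G
\]
respectively. In each case $\mathsf p^2\lesssim\chi^3$. So each function lies within $\Gamma^C\Theta\chi^2\sqrt{\fb/V}$ of its expectation. These expectations are translation invariant. Subtracting the average over translations gives \eqref{conc}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
The property $\mathbf C(\Gamma/3)$ is empty. Propositions \ref{close} and \ref{reset} together multiply the level by $\Gamma/4$. Hence every admissible level is reached in a bounded number of steps.
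\end{proof}

\section{Edge statistics}\label{sec:edge}

From now on, $a\prec b$ means that for each fixed $\nu>0$ we have $a\le N^\nu b$ w.h.p. By \eqref{Wuse}, all results above apply to levels $\chi\le N^{1/3-c}$. Since $\theta$ is arbitrary, powers of $\Theta$ and $\Gamma$ are $\prec1$, and we may choose $\xi^6=\Theta\varepsilon(\chi)$.

\subsection{Eigenvector estimates}

By \eqref{bounds} and $\|G\|\ge\la G^3\ra/\la G^2\ra$, we have $t^2/\Gamma\le E_s-\lambda_1(H_s)\le2t^2$. Use Lemma \ref{local}, scaling, and monotonicity in $E$. Uniformly for $2\le\chi\le N^{1/3-c}$, the resolvent $R=(\lambda_1+\chi^{-2}-H)^{-1}$ then satisfies
\begin{equation}\label{static}
|R^2|_\infty\prec\chi,\qquad\|R^2\|_\loc\prec\chi\,\varepsilon(\chi)^{0.7}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{deloc}]
Take $\chi^{-2}=N^{-2/3+\nu}$. Then $|\psi_i(x)|^2\le4\chi^{-4}(R^2)_{xx}\prec N^{-1+3\nu/2}$.
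\end{proof}

We also note a stability property. Since $-\partial_E\la G^2\ra=2\la G^3\ra$, the bounds \eqref{bounds} give
\begin{equation}\label{stab}
|E-E_s|\lesssim\xi^{2.1}t^2\qquad\text{if }\la(E-H_s)^{-2}\ra=(1+O(\xi^{2.1}))\chi .
\end{equation}
The eigenvalues of $(E-H_s)^{-1}$ and $G_s$ then agree up to a relative error $\lesssim\xi^{2.1}$.

\begin{proposition}\label{inputs}
Let $\omega>0$ be sufficiently small, and put $\chi=1/t=N^{1/3-\omega}$ and $K=N/\chi^3=N^{3\omega}$. Let $G=(E-H)^{-1}>0$ be determined by $\la G^2\ra=\chi$. Put $g=G\dg$, $T=G^\circ$ and $\mathsf m=\tr(G^3\,S^\perp g)/\tr G^3$. Then $E-\lambda_1\prec t^2$ and
\[
\textup{(a)}\ \ \|G^{1/2}(S^\perp g-\mathsf m)G^{1/2}\|\prec K^{-0.35}\chi,\qquad
\textup{(b)}\ \ \|S^\perp TS^\perp\|\prec K^{-1.4}\chi,\qquad
\textup{(c)}\ \ |\mathsf m-\E\mathsf m|\prec\chi\varsigma .
\]
\end{proposition}

\begin{proof}
By scaling we may replace $H$ by $H_s$ with $s=1-t$. Here $\varepsilon(\chi)\le2/K$, so we can take $\xi^{2.1}\prec K^{-0.35}$. By \eqref{stab}, $G\le2G_s$ and $\|g-G_s\dg\|_\infty\prec K^{-0.35}t$.

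(a) The matrix $S^\perp G_s\dg$ differs from $A_s$ by a scalar. So \eqref{bounds} gives (a) with some scalar $\mathsf m'$ in place of $\mathsf m$. Taking the trace against $G^2$ shows that $|\mathsf m-\mathsf m'|\prec K^{-0.35}t$, and (a) follows.

(b) Since $T\le4T_s$, it suffices to treat the flow. In this paragraph and the next, $\chi$ and $t$ are the running parameters, and $r=t\|S^\perp TS^\perp\|$. Put $\chi_*=N^{1/3-\epsilon/20}$. Apply Lemma \ref{smooth} at level $\chi_*$ with one fixed small $\theta$. By \eqref{Wuse}, $\Pi(\chi_*)=J$, so $r\le N^{-c}$ at that level, with $c$ independent of $\omega$. At later times, \eqref{dT} and $TST\le\|T\|T$ show that the drift of $tS^\perp TS^\perp$ is at most $\xi^2\chi r$. It remains to bound its rate.

Proposition \ref{flow} at level $\chi_*/4$, with scaling, gives a point $E'>E_s$ such that $E'-\lambda_1(H_s)\le C\chi_*^{-2}$ and $G'=(E'-H_s)^{-1}$ satisfies $|SG'^\circ S|_{3/2}\le N^{-c}$. Integrating \eqref{static} from $E_s$ to $E'$ gives $\|G-G'\|_\loc\prec tK^{-0.7}$, where $G-G'\ge0$. For a unit vector $f$, put $P=G(S^\perp f)G$, so that $\|P\|_2^2\le\|G\|^2\chi r$. Using $(S^\perp)^2\le S^2$ and \eqref{Snorm}, the rate is at most the supremum over $f$ of
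\[
Ct^2\sum_z\|PS_zG\|_S^2\le Ct^2\sum_{a,z}(SP^\circ S)_{az}\Big(\|G-G'\|_\loc^2+(SG'^\circ S)_{az}\Big)\prec\chi\big(K^{-1.4}r+N^{-c}\big).
\]
The last step uses \eqref{kernel}. By \eqref{freedman}, $\sup r\prec N^{-c/2}+K^{-0.7}(\sup r)^{1/2}$. For small $\omega$ this gives (b).

(c) Put $\tilde A=S^\perp g-\mathsf m$. The gradient of $\mathsf m$ is $\nabla^0-(\tr\nabla^0)\,G^3/\tr G^3$, where
\[
\nabla^0=\big(G^3\tilde AG+G^2\tilde AG^2+G\tilde AG^3+G\,S^\perp(G^3)\dg\,G\big)/\tr G^3 .
\]
By (a), $\|G^2\tilde AG\|_2\prec N^{1/2}\chi^{7/2}$. The same bound holds for $\|G\,S^\perp(G^3)\dg\|_2$. It follows that $|\tr\nabla^0|\prec\chi$, and that Lemma \ref{super}(b) applies with $Q=G$ and $\mathsf{pq}\prec\chi N^{-1/2}$. Finally, $\fb(\chi)/N\le C\varsigma^2$.
\end{proof}

\subsection{The Gaussian shift}

Fix a small $\delta>0$, and put $t_1=1/\chi_1=N^{-1/3+\delta}$ and $s_1=1-t_1$. Define
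\[
\cE=\min_{E>\lambda_1(H_{s_1})}\Big(E+t_1\big\la(E-H_{s_1})^{-1}\big\ra\Big).
\]
We shall see that $\cE$ is the edge of $H_{s_1}$ plus a GUE matrix of variance $t_1$.

\begin{proposition}\label{clt}
The L\'evy--Prokhorov distance between the laws of $(\cE-\E\cE)/\varsigma$ and $\sigma\mathcal Z/\varsigma$ tends to zero.
\end{proposition}

\begin{proof}
Take $\xi=N^{-c}$ with $c>0$ small and fixed. The minimum is attained where $\la G^2\ra=\chi_1$, and there $\nabla\cE=t_1G^2/N$. By \eqref{stab} and Lemma \ref{super}(a), $N\E_s\nabla\cE=X_s+R_s$ with $\pm R_s\le C\xi U_s$. By \eqref{Snorm} and Lemma \ref{local}, $\|U_s\|_S^2\prec N\chi\fb(\chi)$. Since $N\fb(\chi_1)\le CN^2\varsigma^2$, we get $\int\|R_s\|_S^2\,ds=o(N^2\varsigma^2)$. By \eqref{CO} and the Dambis--Dubins--Schwarz theorem, it suffices to prove that, in probability,
\begin{equation}\label{QV}
\int_0^{s_1}\|X_s\|_S^2\,ds=N^2\sigma^2+o(N^2\varsigma^2).
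\end{equation}
We split the integral at $t=N^{-c'}$, where $c'>0$ is much smaller than $c$. All processes are stopped at $\tau$.

\smallskip\noindent\emph{Late times.} The integrated drift of $X$ has squared $S$-norm $\prec\xi^2N\chi\fb$. The expected squared $S$-norm of its martingale part has derivative at most $4\E\tr(STS\,X^\circ)$. For $\chi\le\Gamma$ this is $\lesssim N/M$. For $\chi\ge\Gamma$, Lemma \ref{smooth} gives $STS\le C\chi\Pi^2+C\chi S/\Gamma$. As $X^\circ$ is positive semidefinite,
\[
\tr(STS\,X^\circ)\le C\chi\|X\|_2^2/V+C\chi\|X\|_S^2/\Gamma .
\]
Here $\|X\|_2^2\lesssim N\chi^3$. By \eqref{vol}, $d\ge5$ and Gronwall's inequality,
\[
\E\|X_s\|_S^2\prec N\big(\chi^{1/2}/M+\chi^3/N+\xi^2\chi\fb(\chi)\big).
\]
The integral of this over $t_1\le t\le N^{-c'}$ is $o(N^2\varsigma^2)$.

\smallskip\noindent\emph{Early times.} Put $T_1=(X_{xz}G_{zx})$ and $T_2=X^\circ$. By Lemma \ref{drift}, $\|\dot G\|+\|\dot X\|\prec\chi^C\xi$. So, up to errors of norm $\prec\chi^C\xi$,
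\[
\dot T=TST,\qquad\dot T_1=TST_1+T_1ST,\qquad\dot T_2=TST_2+T_2ST+T_1S\bar T_1+\bar T_1ST_1 .
\]
Applied to a unit vector $f$, the martingale parts are sums of terms $(P\,dH\,QfR)\dg$ with $P,Q,R\in\{G,X\}$. The rates of the entries of such a term sum to at most $CM^{-1}\|P\|^2\|Q\|^2\|R\|^2$. So the martingale parts have norm $\prec\chi^CM^{-1/2}$. Without errors, the solution with initial value $1$ is
\[
T=(1-sS)^{-1},\qquad T_1=(1-sS)^{-2},\qquad T_2=(1+sS)(1-sS)^{-3}.
\]
By Gronwall's inequality, these formulas hold up to $O(\xi^{1/2})$ in norm when $t\ge N^{-c'}$. Now $\|X\|_S^2=\tr(ST_2)$, $S\ge0$ and $\tr S\le CN/M$. Hence the integral up to $s'=1-N^{-c'}$ equals
\[
\sum_k\frac{s'\hat S(k)}{(1-s'\hat S(k))^2}+o(N/M).
\]
The term $k=0$ is at most $N^{2c'}=o(N^2\varsigma^2)$. The sum of the other terms differs from $N^2\sigma^2$ by at most $CN^{-c'/4}\sum_{k\ne0}\hat S(1-\hat S)^{-9/4}$. This is $o(N/M)$ by (A2), because $d\ge5$. We have proved \eqref{QV}.
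\end{proof}

\subsection{Adding a GUE component}

Put $\beta=N^{2/3}$, $\mathcal P=\beta^{-1}\log\tr e^{\beta H}$ and $p_i=e^{\beta(\lambda_i-\mathcal P)}$. We use the test functions
\begin{equation}\label{test}
F_a(H)=\phi\Big(\frac{\mathcal P-a}\varsigma\Big)\prod_{j=1}^k\sum_ip_i^{n_j},
\end{equation}
where $k\ge0$, the $n_j\ge2$ are integers, and $\phi$ is smooth and bounded with bounded derivatives. For $0\le\gamma\le1/2$, let $H^\gamma$ be the Gaussian RBM with profile $(1-\gamma)S+\gamma J$. These profiles satisfy (A1) and (A2) with a common constant.

\begin{proposition}\label{compare}
If $\delta$ is small enough, there is a deterministic $a_N$ such that, for all functions \eqref{test},
\[
\E F_{a_N}(H)-\E F_{\E\cE}(H^{t_1})\to0 .
\]
\end{proposition}

\begin{proof}
Gaussian integration by parts gives $\partial_\gamma\E F(H^\gamma)=-\frac12\E\Delta F(H^\gamma)$, where $\Delta=\sum S^\perp_{xy}\partial_{xy}\partial_{yx}$. Let $F_i$ and $F_{ij}$ denote derivatives in the eigenvalues. Second-order perturbation theory gives
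\begin{equation}\label{Delta}
\Delta F=\sum_{i,j}F_{ij}\la\bar\psi_i\psi_j,S^\perp\bar\psi_i\psi_j\ra+\sum_{i\ne j}\frac{F_i-F_j}{\lambda_i-\lambda_j}\big\la|\psi_i|^2,S^\perp|\psi_j|^2\big\ra .
\end{equation}
We have $F_i=\beta\varphi(p_i)$, where the polynomial $\varphi$ has bounded coefficients, does not depend on $i$, and vanishes at $0$. Consequently
\[
|F_i|\le C\beta p_i,\qquad|F_{ij}|\le C\beta^2(p_ip_j+\delta_{ij}p_i),\qquad\Big|\frac{F_i-F_j}{\lambda_i-\lambda_j}\Big|\le C\beta^2\max(p_i,p_j).
\]
Also $\sum_iF_i=-\partial_aF=O(1/\varsigma)$.

Fix $\omega$ as in Proposition \ref{inputs}, let $\delta\ll\omega$, and apply that proposition to $H^\gamma$. We define $\mathsf m$ with the $S^\perp$ of the original profile, which changes it only by a factor $1-\gamma$. Put $\kappa=N^{-2/3+2\delta}$ and $I_n=\{i:\lambda_i\ge\lambda_1-n\kappa\}$. Outside $I_1$ we have $p_i\le e^{-N^{2\delta}}$, so the terms of \eqref{Delta} with both indices outside $I_1$ are negligible. By \eqref{static},
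\[
\sum_j(\lambda_1+\kappa-\lambda_j)^{-2}\prec N^{4/3},\qquad|I_2|\prec N^{3\delta},\qquad\max_{i\in I_2}\|\psi_i\|_\infty^2\prec N^{3\delta-1}.
\]
By duality, Proposition \ref{inputs}(b) gives, for every matrix $Q$,
\begin{equation}\label{que}
\|S^\perp Q\dg\|_2\prec K^{-0.7}\chi^{1/2}\,\|G^{-1/2}QG^{-1/2}\|_2 .
\end{equation}
For $i,j\in I_2$ this yields $\|S^\perp\bar\psi_i\psi_j\|_2\prec K^{-0.7}\chi^{-3/2}=K^{-0.2}N^{-1/2}$. So the terms of \eqref{Delta} with both indices in $I_2$ sum to $\prec N^{1/3+C\delta}K^{-0.2}$.

Up to negligible errors, the remaining terms are
\[
2\sum_{i\in I_1}F_i\big\la|\psi_i|^2,S^\perp Q_i\dg\big\ra,\qquad Q_i=\sum_{j\notin I_2}\frac{\psi_j\psi_j^*}{\lambda_i-\lambda_j}.
\]
We have
\[
\|G^{-1}(Q_i-G)\|_2^2=|I_2|+\sum_{j\notin I_2}\frac{(E-\lambda_i)^2}{(\lambda_i-\lambda_j)^2}\prec t^4N^{4/3}.
\]
By \eqref{que}, replacing $Q_i$ by $G$ again costs $\prec N^{1/3+C\delta}K^{-0.2}$. By Proposition \ref{inputs}(a),
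\[
\big|\la|\psi_i|^2,S^\perp g\ra-\mathsf m\big|\prec K^{-0.35}t=K^{-1/60}N^{-1/3}\qquad(i\in I_1).
\]
Altogether,
\[
\big|\tfrac12\Delta F+\mathsf m\,\partial_aF\big|\prec N^{1/3+C\delta}K^{-1/60}.
\]
Define $a(\gamma)$ by $a(t_1)=\E\cE$ and $a'(\gamma)=-\E\mathsf m(H^\gamma)$. By Proposition \ref{inputs}(c), $|(\mathsf m-\E\mathsf m)\partial_aF|\prec\chi=N^{1/3}K^{-1/3}$. All these terms are deterministically bounded by $N^C$. Therefore
\[
\Big|\frac d{d\gamma}\E F_{a(\gamma)}(H^\gamma)\Big|\le N^{1/3+C\delta}K^{-1/60}.
\]
The integral over $0\le\gamma\le t_1$ tends to zero when $\delta\ll\omega$. Take $a_N=a(0)$.
\end{proof}

\begin{lemma}\label{airy}
Let $H'$ be a deterministic Hermitian matrix and $N^{-1/3+\delta}\le t\le1$. Suppose that $G=(E-H')^{-1}>0$ satisfies
\[
\la G^2\ra=1/t,\qquad t^3\la G^3\ra=1+O(N^{-c}),\qquad t^2\|G\|\le N^{\delta/2},\qquad\la G\ra\ge1/2 .
\]
Let $\tilde\lambda_i$ be the eigenvalues of $\tilde H=H'+\sqrt t\,H_{\mathrm{GUE}}$, where $H_{\mathrm{GUE}}$ has profile $J$. Put $x_i=\beta(\tilde\lambda_i-E-t\la G\ra)$. Then $(x_i)$ converges in distribution to $(\fa_i)$, jointly with the sums $\sum_ie^{nx_i}$, $n\ge1$.
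\end{lemma}

\begin{proof}
Let $\mu_j$ be the eigenvalues of $H'$, and put $v=t/N$. The $\tilde\lambda_j$ are the positions at time $v$ of Brownian motions started at $\mu$ and Doob-transformed by the Vandermonde determinant $\mathcal V$. Hence $\E\prod_{a=1}^k\tr e^{b_a\tilde H}=\mathcal D_{b_1}\cdots\mathcal D_{b_k}1$, where
\[
\mathcal D_bf(\mu)=\mathcal V(\mu)^{-1}\sum_je^{b\mu_j+vb^2/2}\,(\mathcal Vf)(\mu+vb\,e_j).
\]
Writing each sum as a sum of residues, as in \cite{BH,BC}, gives
\[
\E\prod_{a=1}^k\tr e^{b_a\tilde H}=\oint\!\cdots\!\oint\det\Big[\frac1{z_a+vb_a-z_{a'}}\Big]_{a,a'}\prod_{a=1}^ke^{b_az_a+vb_a^2/2}\prod_j\Big(1+\frac{vb_a}{z_a-\mu_j}\Big)\frac{dz_a}{2\pi i}.
\]
The contours enclose all $\mu_j$, and are nested at mutual distance greater than $\max_avb_a$.

Take $b_a=\beta\vartheta_a$ with fixed $\vartheta_a>0$, and substitute $z_a=E+v\beta w_a$. Let the $a$-th contour follow a fixed vertical line $\operatorname{Re}w_a=\text{const}\geq0$ up to $|\operatorname{Im}z_a|=aN$, and then run horizontally to $-\infty$. Multiply the $a$-th factor by $e^{-b_a(E+t\la G\ra)}$. We expand $\sum_j\log(z-\mu_j)$ to third order at $E$, using $v\beta\|G\|\le N^{-\delta/2}$. The linear and quadratic terms cancel. For $|w_a|\le\log N$, the $a$-th factor is therefore
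\[
\exp\Big(\tfrac13\big((w_a+\vartheta_a)^3-w_a^3\big)+o(1)\Big)
\]
uniformly, and it has Gaussian decay along the vertical line. The modulus of the exact factor decreases in $|\operatorname{Im}z_a|$, so the rest of that line is negligible. On the horizontal parts the factor is at most $e^{-cN^{1/3}}e^{b_a(\operatorname{Re}z_a-E)}$. After the substitution, the determinant becomes $\det[(w_a+\vartheta_a-w_{a'})^{-1}]$.

So $\E\prod_a\sum_ie^{\vartheta_ax_i}$ has a limit that does not depend on $H'$ or $t$. The case $H'=0$, $t=1$ is the GUE, for which the limit is $\E\prod_a\sum_ie^{\vartheta_a\fa_i}$ \cite{Oko}. These Laplace transforms determine the correlation measures, and these determine the Airy process. Their convergence for all $\vartheta_a>0$ also controls both tails of the exponential sums. This gives the claim, as in \cite{Sos,SodICM}.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

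\begin{proof}
Pass to a subsequence along which $\sigma/\varsigma$ converges. We have $H^{t_1}\overset d=H_{s_1}+\sqrt{t_1}\,H_{\mathrm{GUE}}$. By Proposition \ref{flow} and \eqref{stab}, w.h.p.\ the matrix $H'=H_{s_1}$ satisfies the hypotheses of Lemma \ref{airy}, with $E+t_1\la G\ra=\cE$. Apply that lemma conditionally on $H_{s_1}$, and then apply Proposition \ref{clt}. For the matrix $H^{t_1}$, the pair $((\mathcal P-\E\cE)/\varsigma,(p_i))$ thus has the same limit law as
\[
\Big(\frac{\sigma\mathcal Z+N^{-2/3}\log\sum_je^{\fa_j}}\varsigma,\ \Big(\frac{e^{\fa_i}}{\sum_je^{\fa_j}}\Big)_i\Big).
\]
The functions $\sum_ip_i^n$, $n\ge2$, are continuous and separate points on the compact set $\{p_1\ge p_2\ge\cdots\ge0,\ \sum p_i\le1\}$. By Proposition \ref{compare} and the Stone--Weierstrass theorem, the pair $((\mathcal P-a_N)/\varsigma,(p_i))$ for $H$ has the same limit. The limiting weights are positive, and $\lambda_i=\mathcal P+N^{-2/3}\log p_i$. This proves Theorem \ref{main}. Corollary \ref{three} follows by comparing $\sigma$ with $N^{-2/3}$.
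\end{proof}

\section{Unimodular entries}\label{sec:uni}

\begin{proof}[Proof of Theorem \ref{unimod}]
Write $H_{xx}=h\,\eta_x$, where $h=\sqrt{S_{00}}\asymp M^{-1/2}$ and the $\eta_x$ are independent signs. Let $\psi$ be a unit eigenvector for $\lambda_1$, and put $q=\sum_{x:\eta_x=-1}|\psi(x)|^2$.

We first show that $q\ge c_0>0$ with probability $1-o(1)$. We use the norm bound of Bandeira and van Handel \cite{BvH}. For a symmetric sign matrix with entries $O(M^{-1/2})$ and row variances at most $\rho^2$, it gives norm at most $2\rho+o(1)$ with probability $1-o(1)$, when $M\gg\log N$. The bound is proved through trace moments. The moments for uniform phases are dominated by those for signs, so it also holds in the complex case.

Let $P$ project onto the sites with $\eta_x=1$. By Hoeffding's inequality, the row variances of $PHP$ given $\eta$ are at most $1/2+o(1)$. Hence $\|PHP\|\le\sqrt2+o(1)$ and $\|H\|\le2+o(1)$. The semicircle law \cite{BMP} gives $\lambda_1\ge2-o(1)$. Since $\lambda_1\le\|PHP\|+3\|H\|\sqrt q$, the claim on $q$ follows.

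Let $\lambda_1^x$ be the largest eigenvalue after $\eta_x$ is flipped. By the variational principle,
\begin{equation}\label{flip}
\lambda_1^x-\lambda_1\ge2h|\psi(x)|^2\ \text{ if }\eta_x=-1,\qquad0\le\lambda_1-\lambda_1^x\le2h|\psi(x)|^2\ \text{ if }\eta_x=1 .
\end{equation}
Let $I=[a-w,a+w]$ and $\delta=\mathbb P(\lambda_1\notin I)$. Let $\varphi(\lambda)$ be $\lambda-a$ truncated to $[-w,w]$. As $\varphi$ is nondecreasing,
\begin{align*}
w\sqrt N&\ge\E\Big[\varphi(\lambda_1)\sum_x\eta_x\Big]=\sum_x\E\Big[\mathbf 1_{\eta_x=-1}\big(\varphi(\lambda_1^x)-\varphi(\lambda_1)\big)\Big]\\
&\ge\sum_x\E\Big[\mathbf 1_{\eta_x=-1}(\lambda_1^x-\lambda_1)\big(\mathbf 1_{\lambda_1\in I}-\mathbf 1_{\lambda_1^x\notin I}\big)\Big].
\end{align*}
By \eqref{flip}, the part containing $\mathbf 1_{\lambda_1\in I}$ is at least $2hc_0(1-\delta-o(1))$. In the other part we flip $\eta_x$ and use the second half of \eqref{flip}, which bounds it by $2h\delta$. Thus
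\[
w\sqrt N\ge2h\big(c_0(1-\delta-o(1))-\delta\big).
\]
For $w=c_0h/\sqrt N$ this forces $\delta\ge c_0/5$ for large $L$. The last assertion of the theorem holds because $(NM)^{-1/2}\gg N^{-2/3}$ when $W\ll L^{1/3}$.
\end{proof}

\section{Concluding remarks and open questions}\label{sec:open}

For complex Gaussian entries and $d\ge8$, Theorem \ref{main} describes the edge for every polynomial bandwidth. We have not settled the following cases.

\begin{question}[Dimensions five to seven]
Is $\alpha_d$ optimal for $5\le d\le7$? For $W\le L^{\alpha_d-\epsilon}$ we expect the top eigenvector to be confined to the region with the largest local shift.
\end{question}

\begin{question}[Other entry distributions]
Does Theorem \ref{main} hold for real symmetric matrices and for unimodular entries, with a suitable variance $\sigma^2$? Our proof uses complex Gaussian entries in \eqref{dG} and \eqref{CO}.
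\end{question}

\begin{question}[Dimension four]
For $d=4$ the sum in \eqref{sigma} diverges logarithmically. Is the exact Tracy--Widom threshold then $W=L^{1/3}(\log L)^{1/4}$?
\end{question}

\end{document}
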